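\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[text={150mm,220mm}]{geometry}
\usepackage{titlesec}
\titleformat*{\section}{\centering}
\titleformat{\subsection}[runin]{\bf}{\thesubsection}{4pt}{\bf}[]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\K}{\mathbf{K}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\uu}{\mathbf{u}}

\title{The Critical Value of the High-Dimensional Contact Process\\ to All Orders in $1/d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Xue and Zhao \cite{XZ} bounded the fourth moment of the binary contact path process by means of a random walk on $(\Z^d)^4$ which, for large $d$, seldom moves towards coincidences. We apply this idea to the critical value $\lambda_c$ of the nearest-neighbor contact process, for which the known bounds do not determine even the coefficient of $1/d$. We prove that $\lambda_c$ has an asymptotic expansion to all orders in $s=1/(2d)$, with rational coefficients and with remainder at most $C^n n!\,s^n$ after $n$ terms. It begins $1+s+\frac73s^2+\frac{425}{54}s^3$. An expansion with the same remainder bound holds for oriented percolation. The lace expansion is not used.
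\end{abstract}

\section{Introduction}

\subsection{Background.}

We determine how the critical value of the contact process on $\Z^d$ behaves as $d\to\infty$. Holley and Liggett \cite{HL} proved that it tends to its mean-field value, and Griffeath \cite{Gri} introduced the binary contact path process to bound it from above. His bound and the lower bound of Harris \cite{Har} differ at order $1/d$. The later improvement by Xue \cite{Xue} leaves this gap open.

Much more is known for other models. For self-avoiding walk and for bond percolation, expansions to all orders in $1/(2d)$ were obtained with the lace expansion by Hara and Slade \cite{HS} and by van der Hofstad and Slade \cite{HoSl}. Graham \cite{Gra} proved factorial remainder bounds for self-avoiding walk. For the contact process, the lace expansion gives mean-field critical behavior \cite{Sak} and the first correction to the critical value of the spread-out model \cite{HoSa}. For the nearest-neighbor model, \cite{HoSa} records only the error $O(1/d)$. Recently Kawamoto \cite{Kaw} computed the first few terms for oriented percolation, and named the contact process and the expansion to all orders as further problems. We solve both. We know of no earlier factorial remainder bound for a percolation-type model.

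Informally, the critical value is fixed by a balance: recoveries must compensate those infection attempts which do not fall on an infected site. The fraction of wasted attempts is a two-point correlation. Its equation involves three-point correlations, and so on. Truncating this hierarchy is a classical way of approximating the critical value (cf.\ \cite{Kon}), but there are two obstacles to controlling the error. First, the hierarchy holds for every infection rate, so one needs a quantitative property which singles out the critical one. Second, one must bound correlations of high order at criticality.

For both we use the method of Xue and Zhao \cite{XZ}. They write a moment of a linear system as a weighted expectation over a multi-particle random walk, sort configurations into types by their coincidences, and exploit the fact that a change to a more degenerate type has probability $O(1/d)$. We apply this first to a path-counting linear system whose single step is a long time block of the contact process. This gives a finite-size criterion for survival. We then apply it to as many as $cd$ particles, with their five types replaced by the size of the smallest lattice tree joining the particles. The last step, from truncations analytic in discs of radius $c/N$ to factorial bounds, follows Graham \cite{Gra}, who used the finite-memory walks of Kesten \cite{Kes}.

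\subsection{The model.}

Let $O$ be the origin and $e_1,\dots,e_d$ the unit vectors of $\Z^d$, write $x\sim y$ for nearest neighbors, and put
\[
s=\frac1{2d}.
\]
Each site carries a Poisson process of recovery marks with rate $1$. Each ordered pair of neighbors carries a Poisson process of arrows with rate $\lambda s$. All these processes are independent. We write $(x,u)\to(y,t)$ if some path from $(x,u)$ to $(y,t)$ moves forward in time, changes site only along arrows, and meets no recovery mark. The contact process started from $x$ is $\xi^x_t=\{y:(x,0)\to(y,t)\}$, and $\xi_t=\xi^O_t$. Its generator is
\begin{equation}\label{gen}
\mathcal LF(\xi)=\sum_{x\in\xi}\big[F(\xi\setminus\{x\})-F(\xi)\big]+\lambda s\sum_{x\in\xi}\sum_{y\sim x}\big[F(\xi\cup\{y\})-F(\xi)\big].
\end{equation}
Thus $\lambda$ is the total infection rate, and the rate per edge used in \cite{XZ} is $\lambda s$. The process \emph{survives} if $\PP(\xi_t\ne\emptyset\text{ for all }t)>0$. The critical value $\lambda_c=\lambda_c(d)$ is the infimum of the $\lambda$ for which it survives. It is finite for every $d$ \cite{Har}.

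In \emph{oriented percolation}, time is an integer and each bond from $(x,t)$ to $(y,t+1)$ with $y\sim x$ is open independently with probability $\lambda s$. The sets $\xi^x_t$ are defined through open paths, and the critical value is denoted by $\lambda_c^{\rm op}$.

In both models we set
\[
\tau_t(x)=\PP(x\in\xi_t),\qquad m_t=\sum_x\tau_t(x)=\EE|\xi_t|.
\]
Decomposing a path at time $t$ gives
\begin{equation}\label{sub}
\tau_{t+u}\le\tau_t*\tau_u,\qquad m_{t+u}\le m_tm_u .
\end{equation}
The letters $C$ and $c$ stand for positive absolute constants whose values may vary.

\subsection{Known bounds.}

Let $\gamma_d$ be the probability that simple random walk on $\Z^d$ never returns to its starting point.

\begin{theorem}[\cite{Har,Gri}]\label{old}
For $d\ge3$,
\[
\frac{2d}{2d-1}\le\lambda_c\le\frac1{2\gamma_d-1}.
\]
\end{theorem}

Since $1-\gamma_d=s+O(s^2)$, these bounds read $1+s+O(s^2)$ and $1+2s+O(s^2)$. The upper bound $(2-\gamma_d)/\gamma_d$ of \cite{Xue} is also $1+2s+O(s^2)$. For oriented percolation, $\lambda_c^{\rm op}\ge1$ and $\lambda_c^{\rm op}=1+O(s^2)$; see \cite{CD,HoSa,Kaw}. All we shall use of this is that, for large $d$, both critical values lie in $[1,1+3s]$.

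\subsection{Asymptotic expansions.}

Our main result is the following.

\begin{theorem}\label{main}
There are rational numbers $a_0,a_1,\dots$ and a constant $C$ such that, for all $d\ge1$ and $n\ge1$,
\begin{equation}\label{borel}
\Big|\lambda_c-\sum_{k=0}^{n-1}a_ks^k\Big|\le C^n\,n!\,s^n .
\end{equation}
In particular,
\begin{equation}\label{coeff}
\lambda_c=1+\frac1{2d}+\frac73\,\frac1{(2d)^2}+\frac{425}{54}\,\frac1{(2d)^3}+O(d^{-4}).
\end{equation}
\end{theorem}

\begin{theorem}\label{op}
The bound \eqref{borel} holds for $\lambda_c^{\rm op}$, with another sequence of rational coefficients.
\end{theorem}

\begin{remark}
By \eqref{coeff}, Harris' bound is sharp at order $1/d$ but not at order $1/d^2$, and the upper bounds of \cite{Gri,Xue} are not sharp at order $1/d$. Taking $n$ to be a small multiple of $d$ in \eqref{borel} shows that the series determines $\lambda_c$ up to an error $Ce^{-cd}$. The proof gives a finite algorithm for each $a_k$. We do not decide whether the series diverges or is Borel summable.
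\end{remark}

Section \ref{sec2} derives Theorem \ref{main} from two estimates at criticality, Propositions \ref{mass} and \ref{decay}. These are established in Sections \ref{sec3} and \ref{sec4}. Section \ref{sec5} treats oriented percolation.

\section{Proof of Theorem \ref{main}}\label{sec2}

We show that the correlation functions of the critical process solve, up to an exponentially small error, a finite system of polynomial equations in which $s$ is a parameter. We then study that system for complex values of the parameter. Put
\[
T_d=\lfloor e^{d/40}\rfloor,\qquad \delta=2/T_d .
\]
The first proposition is the property that singles out the critical value.

\begin{proposition}\label{mass}
For all large $d$, at $\lambda=\lambda_c$ we have $m_t\ge1$ for all $t\ge0$, and $m_t\le2$ for all $t\le T_d$.
\end{proposition}

In the rest of this section $d$ is large and $\lambda=\lambda_c$. By \eqref{sub},
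\begin{equation}\label{mt}
1\le m_t\le2^{1+t/T_d}\qquad\text{for all }t\ge 0.
\end{equation}
For a finite nonempty set $B\subset\Z^d$ define
\[
\rho_t(B)=\sum_v\PP(B+v\subset\xi_t),\qquad
\chi=\int_0^\infty e^{-\delta t}m_t\,dt,\qquad
R(B)=\frac1\chi\int_0^\infty e^{-\delta t}\rho_t(B)\,dt .
\]
Then $1/\delta\le\chi<\infty$. The function $R$ is invariant under lattice symmetries, decreases when $B$ grows, and equals $1$ on singletons. Let $w(B)$ be the least number of edges of a connected subgraph of $\Z^d$ containing $B$. The second proposition says that $R$ is small when $w$ is large.

\begin{proposition}\label{decay}
For every $\theta\in(0,1)$ there are $c_\theta>0$ and $d_\theta$ such that, for $d\ge d_\theta$ and every finite nonempty $B\subset\Z^d$,
\[
R(B)\le\theta^{\min\{w(B),\,c_\theta d\}} .
\]
\end{proposition}

\subsection{The correlation hierarchy.}

A coordinate is \emph{active} for $B$ if it is not constant on $B$. Let $j(B)$ be the number of active coordinates. Then
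\[
j(B)\le w(B),\qquad |B|\le w(B)+1 .
\]
Let $\pi$ be the projection that sets the coordinates in a set $I$ to fixed values. A connected graph containing $B$ has an edge in each active direction, and $\pi$ collapses the edges with directions in $I$. Hence
\begin{equation}\label{proj}
w(B)\ge w(\pi B)+\#\{i\in I: i\text{ is active for }B\}.
\end{equation}

The \emph{shape} of $B$ is its class under translations, permutations and reflections of coordinates, and addition or deletion of inactive coordinates. The numbers $|B|$, $j(B)$ and $w(B)$ depend only on the shape. There are finitely many shapes with $w\le N$, and all of them occur in $\Z^d$ if $d\ge N$. We write $o$ for the one-point shape and $E$ for the shape of $\{O,e_1\}$. For $x\in B$ and $y\sim x$, let $B^{x,y}=(B\setminus\{x\})\cup\{y\}$.

\begin{lemma}\label{moves}
Let $|B|\ge2$, $x\in B$, $y=x\pm e_i$, and let $B'$ be $B^{x,y}$ or $B\cup\{y\}$. Then $|w(B')-w(B)|\le1$. If $i$ is inactive for $B$, then $w(B')=w(B)+1$.
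\end{lemma}

\begin{proof}
Adding the edge $\{x,y\}$ to a connected graph containing one of $B,B'$ gives a connected graph containing both. If $i$ is inactive for $B$, then it is active for $B'$, and $B'$ projects onto $B$. Now apply \eqref{proj}.
\end{proof}

For a function $f$ of shapes put $\nabla_{x,y}f(B)=f(B^{x,y})-f(B\cup\{y\})$. For $\ell,z\in\mathbb C$ define
\begin{equation}\label{K}
\K_{\ell,z}f(B)=\frac{\ell}{|B|}\sum_{x\in B}\Big\{\big(1-2j(B)z\big)\nabla_{x,x^*}f(B)+z\sum_{y}\nabla_{x,y}f(B)\Big\}.
\end{equation}
Here $x^*$ is a neighbor of $x$ in an inactive direction, and $y$ runs over the $2j(B)$ neighbors of $x$ in active directions. The definition does not refer to $d$. Note that $\K_{\ell,z}f(o)=\ell\,(f(o)-f(E))$.

Applying \eqref{gen} to the indicator of $\{B\subset\xi\}$ and summing over translates, we get
\[
\frac{d}{dt}\rho_t(B)=-|B|\rho_t(B)+\lambda s\sum_{x\in B}\sum_{y\sim x}\nabla_{x,y}\rho_t(B)=|B|\,\big(\K_{\lambda,s}\rho_t(B)-\rho_t(B)\big).
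\]
The second equality holds because $x$ has $2(d-j(B))$ neighbors in inactive directions, all equivalent by symmetry. Since $\rho_0(B)=1_{\{|B|=1\}}$, taking Laplace transforms gives
\begin{equation}\label{hier}
|B|\,\big(\K_{\lambda,s}R(B)-R(B)\big)=\delta R(B)-\chi^{-1}1_{\{|B|=1\}} .
\end{equation}
We record two consequences of \eqref{K} and \eqref{hier}, in a weak form that will also hold for oriented percolation. For $B\subset\Z^d$,
\begin{equation}\label{defect}
|\K_{\lambda,s}R(B)-R(B)|\le2\delta,\qquad |\K_{\lambda,s}f(B)|\le e^{2|B|}\sup|f| .
\end{equation}

\subsection{Truncation.}\label{trunc}

Fix $N\ge1$. Consider pairs $\uu=(\ell-1,f)$, where $\ell\in\mathbb C$ and $f$ is a complex function on the shapes with $1\le w\le N$. We always extend $f$ by $f(o)=1$ and by $f(B)=0$ for $w(B)>N$. Define
\[
\|\uu\|_\epsilon=\max\Big\{|\ell-1|,\ \max_{1\le w(B)\le N}\epsilon^{-w(B)}|f(B)|\Big\},\qquad
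\Phi_z(\uu)=\big(\ell-\K_{\ell,z}f(o),\ \K_{\ell,z}f\big).
\]
The map $\Phi_z(\uu)$ is polynomial in $(z,\uu)$ with rational coefficients. Its fixed points are the solutions of $f(B)=\K_{\ell,z}f(B)$ for $0\le w(B)\le N$. Let $\epsilon_0=1/100$.

\begin{lemma}\label{ball}
If $0<\epsilon\le\epsilon_0$, $N|z|\le\epsilon^3$ and $\|\uu\|_\epsilon\le1$, then $\|\Phi_z(\uu)\|_\epsilon\le20\epsilon$.
\end{lemma}

\begin{proof}
We have $|\ell|\le2$ and $|f|\le\epsilon^w$ on all shapes. The first component of $\Phi_z(\uu)$ is $\ell f(E)$, of modulus at most $2\epsilon$. If $1\le w=w(B)\le N$, then Lemma \ref{moves} and $j(B)\le N$ give
\[
|\K_{\ell,z}f(B)|\le2\big\{(1+2N|z|)\,2\epsilon^{w+1}+2N|z|\cdot2\epsilon^{w-1}\big\}\le20\epsilon^{w+1}.\qedhere
\]
\end{proof}

By Cauchy's estimate, under the same conditions on $\epsilon$ and $z$, the map $\Phi_z$ is Lipschitz on the ball $\{\|\uu\|_\epsilon\le1/2\}$ with constant $40\epsilon\le2/5$. It also maps this ball into itself. So it has a unique fixed point $\uu_N(z)=(\Lambda_N(z)-1,f^N_z)$ in the ball. These balls are nested, so the fixed point does not depend on the admissible choice of $\epsilon$. Moreover,
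\begin{equation}\label{stab}
\|\uu-\uu_N(z)\|_\epsilon\le2\|\Phi_z(\uu)-\uu\|_\epsilon\qquad\text{whenever }\|\uu\|_\epsilon\le1/2 .
\end{equation}
The iterates $\Phi_z^m(0)$ are polynomials in $z$ and converge uniformly for $|z|\le r_N:=\epsilon_0^3/N$. Hence $\uu_N$ is holomorphic inside this disc and continuous up to its boundary, with $|\Lambda_N|\le2$.

\begin{lemma}\label{taylor}
The coefficient of $z^k$ in $\Lambda_N$ is the same for all $N\ge\max\{3k,1\}$. This coefficient $a_k$ is rational, $a_0=1$, and $|a_k|\le2(Ak)^k$ for $k\ge1$, where $A=3\epsilon_0^{-3}$.
\end{lemma}

\begin{proof}
Fix $N$, let $z\neq0$ be small, and take $\epsilon=((N+1)|z|)^{1/3}$. Then
\[
|\Lambda_N(z)-1|\le20\epsilon,\qquad \|\Phi_z^m(0)-\uu_N(z)\|_\epsilon\le(40\epsilon)^m=O(|z|^{m/3}).
\]
The first bound gives $\Lambda_N(0)=1$. By the second, each Taylor coefficient of $\uu_N$ equals that of a sufficiently high iterate, and so is rational.

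Next, $|f_z^{N+1}(B)|\le\epsilon^{N+1}$ when $w(B)=N+1$. Deleting these values from $\uu_{N+1}(z)$ gives a point $\uu$ of level $N$ with $\|\uu\|_{\epsilon_0}\le1/2$ and $\|\Phi_z(\uu)-\uu\|_{\epsilon_0}=O(\epsilon^{N+1})$, where the constant depends on $N$. By \eqref{stab},
\[
\Lambda_{N+1}(z)-\Lambda_N(z)=O(|z|^{(N+1)/3}).
\]
So the two coefficients of $z^k$ agree when $3k\le N$. The bound on $a_k$ is Cauchy's estimate for $\Lambda_{3k}$.
\end{proof}

\subsection{Comparison with the critical value.}\label{compare}

We now prove \eqref{borel}. Apply Proposition \ref{decay} with $\theta=\epsilon_0/20$. Let $N=\lfloor c_1d\rfloor$, where the absolute constant $c_1\le c_\theta$ is so small that
\[
eANs\le1/2,\qquad \epsilon_0^{-N}\le e^{d/80}.
\]
Let $\uu$ consist of $\lambda_c-1$ and the values of $R$ on the shapes with $1\le w\le N$. For large $d$ we have $\|\uu\|_{\epsilon_0}\le1/2$. The discarded values of $R$ are at most $\theta^N$. Hence \eqref{defect} gives
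\[
\|\Phi_s(\uu)-\uu\|_{\epsilon_0}\le\epsilon_0^{-N}\big(2\delta+e^{2(N+1)}\theta^N\big)\le Ce^{-d/80}+e^22^{-N}.
\]
Since $s\le r_N/2$, we may use \eqref{stab}, and we obtain
\begin{equation}\label{close}
|\lambda_c-\Lambda_N(s)|\le Ce^{-cd}.
\end{equation}

Let $M=\lfloor N/3\rfloor$ and $1\le n\le M$. Use Lemma \ref{taylor} for the coefficients of $\Lambda_N$ of order at most $M$, and Cauchy's estimate on the circle of radius $r_N$ for the others. This gives
\[
\Big|\Lambda_N(s)-\sum_{k<n}a_ks^k\Big|\le\sum_{k=n}^M2(Aks)^k+\sum_{k>M}2\cdot2^{-k}\le4(Ans)^n+2^{1-M},
\]
because consecutive terms of the first sum have ratio at most $eANs\le1/2$. Now $n^n\le e^nn!$ and $e^{-cd}\le n!\,(cd)^{-n}$. Together with \eqref{close}, this proves \eqref{borel} for large $d$ and $n\le M$.

In all remaining cases $ns\ge c$. The left side of \eqref{borel} is then at most
\[
\sup_d\lambda_c(d)+\sum_{k<n}2(Ans)^k\le(Cns)^n,
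\]
so \eqref{borel} holds as well.

\subsection{The first coefficients.}

Take $N=9$ and write $\ell=\Lambda_N(z)$, $f=f_z^N$. By Lemma \ref{moves}, the property that $f(B)=O(z^{w(B)})$ for all $B$ is preserved by $\Phi_z$. It therefore holds for the fixed point. Since $w(B\cup\{y\})\ge w(B)$, formula \eqref{K} gives
\[
f(B)=\frac z{|B|}\sum_{(x,y):\,w(B^{x,y})=w(B)-1}f(B^{x,y})+O(z^{w(B)+1}).
\]
We use the name of a shape for the value of $f$ on it. This rule gives $E=z+O(z^2)$ and the following leading terms.
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|l|c|c}
\text{shape}&\text{representative}&\text{moves lowering }w&\text{leading term}\\\hline
P&\{e_1,e_2\}&4E&2z^2\\
P'&\{O,2e_1\}&2E&z^2\\
L&\{O,e_1,e_2\}&2E&\frac23z^2\\
L'&\{O,e_1,2e_1\}&2E&\frac23z^2\\
U&\{O,e_1+e_2+e_3\}&6P&6z^3\\
V&\{O,e_3,e_1+e_2\}&P+2L&\frac{10}9z^3\\
Y&\{e_1,e_2,e_3\}&3L&\frac23z^3\\
S&\{O,e_1,e_2,e_3\}&3L&\frac12z^3\\
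Z&\{e_2,O,e_1,e_1+e_3\}&2L&\frac13z^3
\end{array}
\]
The equations for the shapes $o$, $E$, $P$ and $L$ are
\begin{align*}
1&=\ell(1-E),\\
E&=\ell\big\{(1-2z)(P-L)+z(1-E)+z(P'-L')\big\},\\
P&=\ell\big\{U-V+2z(E-L)\big\}+O(z^4),\\
L&=\tfrac\ell3\big\{(Y-S)+2(V-Z)+2z(P-L)+2z(E-L)+2zL\big\}+O(z^4).
\end{align*}
In the last line, the terms carrying $z$ come, in order, from the center moving onto an end, an end moving onto the center, and an end moving to $e_1+e_2$.

The first two equations give $E=z+\frac43z^2+O(z^3)$ and $\ell=1+z+O(z^2)$. The last two then give
\[
P=2z^2+\tfrac{74}9z^3+O(z^4),\qquad L=\tfrac23z^2+\tfrac{163}{54}z^3+O(z^4).
\]
Substituting back, $E=z+\frac43z^2+\frac{227}{54}z^3+O(z^4)$. Therefore
\[
\ell=\frac1{1-E}=1+z+\tfrac73z^2+\tfrac{425}{54}z^3+O(z^4).
\]
This proves \eqref{coeff} and finishes the proof of Theorem \ref{main}. \qed

\section{Proof of Proposition \ref{mass}}\label{sec3}

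The main step is the following finite-size criterion.

\begin{lemma}\label{criterion}
Let $d$ be large and $\lambda\le1+3s$. If $m_t\ge2$ for some $t\le T_d$, then the process survives.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{mass}]
For fixed $t$, the mean $m_t$ is continuous in $\lambda$, by dominated convergence in the monotone coupling. If $m_t<1$ at $\lambda_c$, the same holds at some $\lambda>\lambda_c$. There $\PP(\xi_{nt}\ne\emptyset)\le m_t^n\to0$, a contradiction. If $m_t>2$ at $\lambda_c$ for some $t\le T_d$, the same holds at some $\lambda<\lambda_c$, which contradicts Lemma \ref{criterion}.
\end{proof}

Griffeath's bound comes from the second moment of the number of infection paths. That count loses at order $1/d$, because it distinguishes paths which separate and soon meet again. To prove Lemma \ref{criterion} we record a path only at the multiples of a long time $T$. A loop then matters only if it straddles one of those times.

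\subsection{Preparation.}

Let $\lambda\le2$ and let $p_t$ be the transition function of rate-one simple random walk. Counting infection paths gives $\tau_t\le e^{(\lambda-1)t}p_{\lambda t}$. The Bessel function $I_0$ satisfies $I_0(u)\le e^{u^2/4}$, so
\begin{equation}\label{heat}
p_t(x)\le p_t(O)=\big(e^{-t/d}I_0(t/d)\big)^d\le e^{-t+t^2/(4d)} .
\end{equation}
It follows that
\begin{equation}\label{short}
m_t\le e^{(\lambda-1)t}\quad\text{for all }t,\qquad\|\tau_t\|_\infty\le Ce^{-t/2}\quad\text{for }t\le d/4 .
\end{equation}
Put $\sigma_t=\tau_t*\tau_t$ and
\[
H_t(a,b)=\sum_y\PP\big(y\in\xi_t^O,\ y+b\in\xi_t^a\big).
\]
Then $H_t(O,O)=m_t$ and $H_t(O,b)=\rho_t(\{O,b\})$. Reversing time in the graphical representation shows that $H_t(a,b)=H_t(b,a)$.

\begin{lemma}\label{cov}
For all $a,b\in\Z^d$ and $t\ge0$,
\begin{equation}\label{covineq}
H_t(a,b)\le\sigma_t(b-a)+3\int_0^tH_u(a,O)\,\sigma_{t-u}(b)\,du .
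\end{equation}
\end{lemma}

\begin{proof}
We use the covariance identity of \cite{LP}. Let $F,F'$ be square-integrable functions of a Poisson process on $[0,t]\times\mathcal E$ with intensity $du\,\nu(de)$. Then
\[
{\rm Cov}(F,F')=\int_0^t\!\int_{\mathcal E}\EE\Big[\EE(D_{u,e}F\,|\,\mathcal F_{u-})\,\EE(D_{u,e}F'\,|\,\mathcal F_{u-})\Big]\nu(de)\,du,
\]
where $D_{u,e}F$ is the change in $F$ caused by adding the point $(u,e)$, and $\mathcal F_{u-}$ is generated by the points before time $u$.

Take $F=1_{\{y\in\xi^O_t\}}$ and $F'=1_{\{y+b\in\xi^a_t\}}$. Let $e$ be an arrow from $v$ to $v'$, or a recovery mark at $v=v'$. Adding it at time $u$ can change $F$ only if $v\in\xi_u^O$ and $(v',u)\to(y,t)$. Hence
\[
|\EE(D_{u,e}F\,|\,\mathcal F_{u-})|\le1_{\{v\in\xi^O_u\}}\,\tau_{t-u}(y-v'),
\]
and similarly for $F'$. The marks and arrows based at $v$ have total rate $1+\lambda\le3$. Summing over $y$, and then over $v$, gives \eqref{covineq}.
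\end{proof}

\subsection{Upper bound on the second moment.}

Assume the hypotheses of Lemma \ref{criterion}, and let $T\le T_d$ be the first time at which $m_T\ge2$. By \eqref{sub} and \eqref{short}, we have $m_t\le C$ for $t\le T+1$, and $T\ge(\log2)/(3s)\ge d/4$. Define a linear system by $\eta_0=1_{\{O\}}$ and
\[
\eta_n(y)=\frac1{m_T}\sum_x\eta_{n-1}(x)\,1_{\{(x,(n-1)T)\to(y,nT)\}} .
\]
Its total mass $W_n=\sum_y\eta_n(y)$ has mean one and vanishes when $\xi_{nT}=\emptyset$. So $\PP(\xi_{nT}\ne\emptyset)\ge1/\EE W_n^2$, and it suffices to bound $\EE W_n^2$ uniformly in $n$. Different time blocks are independent, and therefore
\[
\EE W_n^2=\sum_b\G^n(O,b),\qquad\G=H_T/m_T^2 .
\]

We compare $\G$ with the transition matrix $Q(a,b)=(q*q)(b-a)$, where $q=\tau_T/m_T$. This describes the difference of two independent random walks with step law $q$. Let
\[
g(a)=1_{\{a\ne O\}}\int_0^{T+1}\sigma_t(a)\,dt .
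\]
Since $\tau_{t+u}\ge e^{-u}\tau_t$, we have $\sigma_t(a)\le e^2g(a)$ for $a\ne O$ and $t\le T$. For such $a$ and $t$, Lemma \ref{cov} gives $H_t(a,O)=H_t(O,a)\le Cg(a)$. Insert this into Lemma \ref{cov} once more. We find an absolute constant $C_1\ge1$ such that, for $a,b\ne O$,
\begin{equation}\label{Gb}
\begin{gathered}
\G(O,O)\le\tfrac12,\qquad\G(O,b)\le C_1g(b),\qquad\G(a,O)\le C_1g(a),\\
\G(a,b)\le Q(a,b)+C_1g(a)g(b).
\end{gathered}
\end{equation}
Thus the pair moves freely between interactions, and one excursion from an interaction to the next has total weight
\[
\kappa=\sum_{n\ge0}\langle g,Q^ng\rangle ,
\]
where $\langle\cdot,\cdot\rangle$ is the inner product of $\ell^2(\Z^d)$. In the next subsection we show that
\begin{equation}\label{kappa}
\sum_{n\ge1}\sup_{a,b}Q^n(a,b)\le Cd\,e^{-d/16},\qquad \kappa\le C\big(\sqrt s+T^2d\,e^{-d/16}\big).
\end{equation}
Since $T\le e^{d/40}$, we then have $3C_1^2\kappa<1$ for large $d$.

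We now sum over the excursions. By \eqref{kappa}, the function $\Gamma=\sum_{n\ge0}Q^ng$ is finite. It satisfies $\Gamma=g+Q\Gamma$ and $\langle g,\Gamma\rangle=\kappa$. For $\alpha>0$ put $\beta=\|g\|_1+\alpha\kappa$ and
\[
F(O)=1+2C_1\beta,\qquad F(a)=1+\alpha\Gamma(a)\quad(a\ne O).
\]
By \eqref{Gb}, $\G F(O)\le F(O)/2+C_1\beta\le F(O)$, and for $a\ne O$,
\[
\G F(a)\le F(a)-\alpha g(a)+C_1g(a)\big(F(O)+\beta\big)\le F(a)+g(a)\big(C_1+3C_1^2\beta-\alpha\big).
\]
Because $3C_1^2\kappa<1$, the last bracket is negative for large $\alpha$. Then $\G F\le F$ and $F\ge1$, so $\EE W_n^2\le F(O)$ for all $n$. This proves Lemma \ref{criterion}, given \eqref{kappa}.

\subsection{Smallness of the excursion weight.}

By \eqref{sub}, \eqref{short} and the bound $m_t\le C$,
\begin{equation}\label{sup}
\|\tau_t\|_\infty\le C\big(e^{-t/2}+e^{-d/8}\big),\qquad t\le T+1 .
\end{equation}
The same bound holds for $\sigma_t$, and $\|\sigma_t\|_1\le C$. Every $a\ne O$ has at least $2d$ images under the symmetries fixing $O$, so also $\sigma_t(a)\le Cs$. Using $\min\{s,e^{-t/2}\}\le\sqrt s\,e^{-t/4}$, we get
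\begin{align*}
\langle g,g\rangle&\le2\int_0^{T+1}\sup_{a\ne O}\sigma_t(a)\int_0^t\|\sigma_u\|_1\,du\,dt\\
&\le C\int_0^{T+1}(1+t)\big(\sqrt s\,e^{-t/4}+e^{-d/8}\big)dt\le C\big(\sqrt s+T^2e^{-d/8}\big).
\end{align*}

Since $T\ge d/4$, \eqref{sup} gives $\|q^{*n}\|_\infty\le\|q\|_\infty\le Ce^{-d/8}$. To obtain decay in $n$, take $n$ independent steps with law $q$, and let $\nu_i$ be the number of them whose $i$-th coordinate is nonzero. By symmetry, $\nu_i$ is binomial with success probability $r\ge(1-q(O))/d\ge1/(2d)$.

Given the absolute values of all coordinates of all steps, the signs of the nonzero ones are independent and fair. By Erd\H os' inequality \cite{Erd}, a sum of $\nu$ nonzero numbers with such signs takes any given value with probability at most $2^{-\nu}\binom\nu{\lfloor\nu/2\rfloor}\le(1+\nu)^{-1/2}$. Applying this to four coordinates and using H\"older's inequality,
\[
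\|q^{*n}\|_\infty\le\EE\prod_{i=1}^4(1+\nu_i)^{-1/2}\le\EE\frac2{(\nu_1+1)(\nu_1+2)}\le\frac2{n^2r^2}\le\frac{8d^2}{n^2}.
\]
Summing $\min\{Ce^{-d/8},8d^2/n^2\}$ over $n\ge1$ gives the first bound in \eqref{kappa}. The second follows, because $\langle g,Q^ng\rangle\le\|g\|_1^2\sup_{a,b}Q^n(a,b)$ and $\|g\|_1\le CT$. \qed

\section{Proof of Proposition \ref{decay}}\label{sec4}

Let $\lambda=\lambda_c$. We bound $R(B)$ by running coalescing random walks from the points of $B$. Either they all merge, which is unlikely because $w$ tends to increase, or two of them remain and their difference is spread out.

\begin{proof}[Proof of Proposition \ref{decay}]
The claim is trivial for singletons. Let $|B|\ge2$ and $n=\min\{w(B),\lceil c_\theta d\rceil\}$, where $c_\theta\le1/2$ is chosen below. If $B$ has more than $n+1$ points, replace it by any $n+1$ of them. This can only increase $R(B)$. So we may assume that $|B|\le n+1$ and $w(B)\ge n$, and we must show that $R(B)\le\theta^n$.

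Let $B_t$ be the set occupied by coalescing simple random walks of rate $\lambda$, started from $B$. Its generator is
\[
\mathcal GF(B')=\lambda s\sum_{x\in B'}\sum_{y\sim x}\big[F(B'^{\,x,y})-F(B')\big].
\]
Dropping the terms $-R(B'\cup\{y\})$ from \eqref{hier} gives
\[
\mathcal GR(B')\ge-(\lambda-1)|B'|\,R(B')
\]
for $|B'|\ge2$, and this also holds for singletons. Hence $e^{(\lambda-1)|B|t}R(B_t)$ is a submartingale. With $t_0=d/8$ and $\lambda-1\le3s$, we get
\begin{equation}\label{walks}
R(B)\le e^{n+1}\Big(\PP(|B_{t_0}|=1)+\EE\big[R(B_{t_0});\,|B_{t_0}|\ge2\big]\Big).
\end{equation}

Consider the second term. Summing \eqref{covineq} over $b$ with $a=O$, and using \eqref{mt}, we have
\begin{equation}\label{pairs}
\sum_bR(\{O,b\})\le(\chi^{-1}+3)\int_0^\infty e^{-\delta t}m_t^2\,dt\le CT_d .
\end{equation}
If $|B_{t_0}|\ge2$, then two of the walks have not met, and $R(B_{t_0})$ is at most the value of $R$ on their two positions. Until they meet, the two walks are independent. By \eqref{heat}, the difference of two independent walks takes any given value at time $t_0$ with probability at most $p_{d/4}(O)\le e^{-d/5}$. Summing over pairs of walks,
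\begin{equation}\label{two}
\EE\big[R(B_{t_0});\,|B_{t_0}|\ge2\big]\le C(n+1)^2e^{-d/5}T_d\le Cd^2e^{-d/6}.
\end{equation}

For the first term, put $\vartheta=\theta/(2e^2)$ and $F=\vartheta^w$. On singletons $\mathcal GF=0$. If $|B'|\ge2$, a jump is in an active direction with probability $j(B')/d\le w(B')/d$. So Lemma \ref{moves} gives
\[
\mathcal GF(B')\le\lambda|B'|\,F(B')\Big(\vartheta+\frac{w(B')}{d\vartheta}-1\Big)\le0\qquad\text{if }w(B')\le\vartheta d/2 .
\]
If $w(B')>\vartheta d/2$, then $\mathcal GF(B')\le2|B'|\,\vartheta^{\vartheta d/2-1}$. Therefore
\begin{equation}\label{one}
\PP(|B_{t_0}|=1)\le\EE F(B_{t_0})\le\vartheta^n+2(n+1)\,t_0\,\vartheta^{\vartheta d/2-1}.
\end{equation}

Combining \eqref{walks}, \eqref{two} and \eqref{one},
\[
R(B)\le(\theta/2)^n+C'd^2e^{n-c'd},
\]
where $C',c'>0$ depend only on $\theta$. If $c_\theta$ is small and $d$ is large, the last term is at most $\theta^n/2$ for all $n\le\lceil c_\theta d\rceil$.
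\end{proof}

\section{Proof of Theorem \ref{op}}\label{sec5}

For oriented percolation, define $\rho_t$, $\chi$, $R$, $\sigma_t$ and $H_t$ as before, with sums over integer times in place of integrals. Subsections \ref{trunc} and \ref{compare} use only Proposition \ref{decay}, the bounds \eqref{defect}, Lemma \ref{ball}, and the fact that $\Phi_z(\uu)$ is a polynomial with rational coefficients. We verify these, starting with Proposition \ref{mass}.

\subsection{The finite-size criterion.}

Let $D$ be the step law of simple random walk. The steps of a closed walk can be matched in opposite pairs, so
\begin{equation}\label{srw}
\|D^{*(2k+1)}\|_\infty\le\|D^{*2k}\|_\infty=D^{*2k}(O)\le(2k-1)!!\,s^k\le16^{-k}\qquad\text{for }k\le d/8 .
\end{equation}
Since $\tau_t\le\lambda^tD^{*t}$, this gives \eqref{short}.

To get the analogue of Lemma \ref{cov}, reveal the bonds one at a time in order of their times. Let $e$ be the bond from $(v,u)$ to $(v',u+1)$. The corresponding martingale increment of $1_{\{y\in\xi_t^x\}}$ is $1_{\{e\text{ open}\}}-\lambda s$ times the conditional probability that $e$ is pivotal. That probability is at most $1_{\{v\in\xi^x_u\}}\tau_{t-1-u}(y-v')$. Summing the covariances of the increments gives
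\[
H_t(a,b)\le\sigma_t(b-a)+\lambda\sum_{u=0}^{t-1}H_u(a,O)\,\sigma_{t-1-u}(b).
\]
The symmetry of $H_t$ again follows by reversing time. Take $g(a)=1_{\{a\ne O\}}\sum_{t=0}^T\sigma_t(a)$, so that $\sigma_t(a)\le g(a)$ for $a\neq O$ and $t\le T$. These are all the facts about the model used in Section \ref{sec3}. So Proposition \ref{mass} holds, and with it \eqref{mt} and \eqref{pairs}.

\subsection{The hierarchy.}

Given $\xi_t$, the events $\{x\in\xi_{t+1}\}$ are independent. By inclusion--exclusion,
\[
\rho_{t+1}(B)=\K_{\lambda,s}\rho_t(B),\qquad
\K_{\lambda,s}f(B)=\sum_{(S_x)}f\Big(\bigcup_{x\in B}S_x\Big)\prod_{x\in B}(-1)^{|S_x|+1}(\lambda s)^{|S_x|},
\]
where each $S_x$ runs over the nonempty sets of neighbors of $x$. The coefficients have total absolute value at most $e^{\lambda|B|}$. Moreover,
\[
\K_{\lambda,s}R(B)-R(B)=(e^\delta-1)R(B)-e^\delta\chi^{-1}1_{\{|B|=1\}},\qquad \chi\ge(1-e^{-\delta})^{-1}.
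\]
Hence \eqref{defect} holds.

To remove $d$ from the formula, fix the sizes $k_x=|S_x|$ and choose the elements of the sets $S_x$ one after another, dividing by $\prod_xk_x!$. Call a coordinate \emph{used} if it is active for $B$ or appeared in an earlier choice. Suppose that $j$ coordinates are used so far. A choice is \emph{new} if it is in an unused coordinate. The $2(d-j)$ new options are equivalent by symmetry and have total weight $1-2js$. The other choices are \emph{old}; there are at most $2j$ options, each of weight $s$.

Replacing $(\lambda,s)$ by $(\ell,z)$ in these weights defines $\K_{\ell,z}$. If $f$ vanishes for $w>N$, only terms with all $k_x\le N+1$ contribute. So $\Phi_z(\uu)$ is a polynomial with rational coefficients.

Let $|B|\ge2$, and suppose that $\alpha$ new and $\beta$ old choices produce $B'=\bigcup_xS_x$. We claim that
\begin{equation}\label{newold}
w(B')\ge w(B)+\alpha-2\beta .
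\end{equation}
A newly used coordinate can be inactive for $B'$ only if every choice is in that coordinate, and then $\alpha=1\le\beta$. So at least $\alpha-\min\{1,\beta\}$ of them are active for $B'$. Let $B''$ be obtained from $B'$ by resetting the newly used coordinates to their values on $B$. By \eqref{proj}, $w(B')\ge w(B'')+\alpha-\beta$. Each $x\in B$ either lies in $B''$ or is joined to $B''$ by the edge of one of its old choices. Hence $w(B)\le w(B'')+\beta$, and \eqref{newold} follows.

We can now prove Lemma \ref{ball}. Let $1\le w(B)\le N$. Terms with $w(B')\le N$ have $\alpha\le N+1$, so $j\le3N$ throughout. By \eqref{newold}, we may charge a factor $\epsilon$ to each new choice and $\epsilon^{-2}$ to each old one. Each choice then contributes at most
\[
(1+6N|z|)\,\epsilon+6N|z|\,\epsilon^{-2}\le8\epsilon .
\]
Summing over the $k_x\ge1$, with $|\ell|\le2$,
\[
|\K_{\ell,z}f(B)|\le\epsilon^{w(B)}\big(e^{16\epsilon}-1\big)^{|B|}\le20\epsilon^{w(B)+1}.
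\]
For $B=o$, the term with one choice equals $\ell$. A term with $k\ge2$ choices has $w(B')\ge k-1$, and each choice has total absolute weight at most $2$. Thus
\[
|\K_{\ell,z}f(o)-\ell|\le\sum_{k\ge2}\frac{4^k\epsilon^{k-1}}{k!}\le20\epsilon .
\]

\subsection{Decay of correlations.}

It remains to prove Proposition \ref{decay}. Take $n$, $B$, $\vartheta$ and $F$ as in Section \ref{sec4}. Let $B_t$ now be the set occupied by discrete-time coalescing walks which all jump simultaneously, and let $t_0=\lfloor d/8\rfloor$.

A union bound over one open bond into each point gives $R(B')\le\lambda^{|B'|}\EE[R(B_1)\,|\,B_0=B']$ for $|B'|\ge2$, and this is trivial for singletons. Iterating it yields \eqref{walks}. The bound \eqref{two} follows from \eqref{pairs} and \eqref{srw}.

One step of the walks is a sequence of choices with all $k_x=1$. Suppose that $1\le w(B')\le\vartheta^2d/6$. Then $j\le3w(B')$ throughout the step, so each choice is old with conditional probability at most $\vartheta^2/2$. By \eqref{newold},
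\[
\EE\big[F(B_1)\,|\,B_0=B'\big]\le F(B')\big(\vartheta+\tfrac12\big)^{|B'|}\le F(B').
\]
If instead $w(B')>\vartheta^2d/6$, then $w(B_1)\ge w(B')-|B'|\ge\vartheta^2d/6-n-1$. Hence, in place of \eqref{one},
\[
\PP(|B_{t_0}|=1)\le\vartheta^n+t_0\,\vartheta^{\vartheta^2d/6-n-1}.
\]
For $c_\theta\le\vartheta^2/12$ the last term is exponentially small in $d$, and the proof ends as in Section \ref{sec4}. This proves Theorem \ref{op}. \qed

\end{document}
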